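\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\point}{\par\medskip\noindent\refstepcounter{subsection}%
{\bf \arabic{section}.\arabic{subsection}.} }
\newcommand{\Proof}{\par\medskip{\bf Proof.} }

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\bB}{{\mathbf B}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[On finiteness of Landau--Ginzburg models]
{On finiteness of Landau--Ginzburg models for Fano varieties}
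\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to birational changes of variables, a smooth Fano
variety of any dimension has finitely many toric Landau--Ginzburg
models, and a smooth Fano threefold has finitely many weak ones. This
follows from a boundedness theorem for Laurent polynomials, which is
a mirror counterpart of the boundedness of Fano varieties.
\end{abstract}

\maketitle

Mirror Symmetry predicts that the numbers of rational curves on a
Fano variety $X$ are encoded by the periods of a pencil of
Calabi--Yau varieties. In~\cite{Pr07} Przyjalkowski proposed to look
for this pencil among the pencils of level sets of Laurent
polynomials. He called a Laurent polynomial $f$ a weak
Landau--Ginzburg model for $X$ if the constant terms of its powers
form the regularized quantum period of $X$ and its general level set
is birational to a Calabi--Yau variety. He found such models for
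three Fano threefolds by searching through polytopes that could come
from toric degenerations. Weak models whose Newton polytopes do come
from toric degenerations are now called toric (see~\cite{Pr18}).

This approach has grown into a program for classifying Fano varieties
by classifying Laurent polynomials (see~\cite{CCGGK13}
and~\cite{CKPT21}). Smooth Fano varieties of a given dimension form
finitely many families~\cite{KMM92}, and so do the mildly singular
ones~\cite{Bi21}. The program therefore needs two finiteness
statements on the other side of the mirror. The relevant Laurent
polynomials should form finitely many families, and each Fano variety
should have finitely many models.

Taken literally, both statements fail. Mutations produce infinitely
many toric models for $\PP^2$, one for each Markov triple, and their
Newton polygons are unbounded~\cite{GU10}. So one has to count models
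up to changes of variables. Let $\TT=(\CC^*)^n$ and
$\Omega=\frac{dx_1}{x_1}\wedge\ldots\wedge\frac{dx_n}{x_n}$.

\medskip

{\bf Definition.} Laurent polynomials $f$ and $g$ in $n$ variables
are called \emph{equivalent} if $g=f\circ\varphi$ for a birational
map $\varphi\colon\TT\dashrightarrow\TT$ that preserves $\Omega$ up
to a constant factor.

\medskip

We prove that \emph{in every dimension there are only finitely many
equivalence classes of toric Landau--Ginzburg models of smooth Fano
varieties}. For threefolds the same holds for all weak models
(Theorem~\ref{thm:fano}).

The reason is a statement about Laurent polynomials alone
(Theorem~\ref{thm:main}). Suppose that $f$ is a section of $-kK_Z$ on
some compactification $Z$ of an open subset of the torus on which
$\Omega$ has no zeros. Then a change of variables moves the support
of $f$ into a finite set that depends only on $n$ and $k$. If the
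level sets of $f$ are birational to Calabi--Yau varieties, one can
take for $k$ the smallest order of a pole of $f$ along a toric
divisor. In three variables this number is bounded automatically. In
particular, \emph{one polytope supports, up to equivalence, all
Laurent polynomials that define pencils of $K3$ surfaces}. The
coefficients are arbitrary complex numbers, and no Fano variety is
assumed to exist.

For del Pezzo surfaces the corresponding classification is due to
Kasprzyk, Nill, and Prince~\cite{KNP17}, and Lutz~\cite{Lu24} gave a
geometric proof of it. For threefolds the families of standard models
are studied in~\cite{DHKOP23}; for the expected picture in general
see~\cite{Co23}. Our proof has three parts. A theorem of
Birkar~\cite{Bi23} bounds the pencils birationally, but says nothing
about torus coordinates on them. To bound the coordinates we show
that being a Laurent polynomial is an open condition in log smooth
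families (Proposition~\ref{prop:open}). The closest earlier result is
that of Ji and Moraga~\cite{JM24}, who spread out torus charts in
families of $\QQ$-factorial terminal Fano varieties by means of the
Minimal Model Program. We follow their idea. Our varieties need not
be of Fano type, so we have to prove that the divisor defining the
chart stays big under deformation. Finally, a theorem of Duistermaat
and van der Kallen~\cite{DvdK98} turns boundedness into finiteness.

We do not address the existence of models, and our bounds are not
explicit. For weak models in dimension at least four that are not
toric, we need a bound on the Gorenstein index of the
compactification (see Problem~\ref{prob:index}).

\section{Definitions and conventions}

We work over $\CC$, varieties are irreducible, and $n\geq 2$. For the
Minimal Model Program (MMP) we follow~\cite{KM98}. The discrepancy of
a prime divisor $E$ over $X$ with respect to a pair $(X,B)$ is
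denoted by $a(E,X,B)$. A pair with $B\geq 0$ is
\emph{$\varepsilon$-lc} if $a(E,X,B)\geq\varepsilon-1$ for all $E$.
It is \emph{terminal} if the coefficients of $B$ are less than $1$
and $a(E,X,B)>0$ for all exceptional $E$. A terminal pair stays
terminal after adding a small multiple of an effective $\QQ$-Cartier
divisor.

A \emph{birational contraction} is a birational map whose inverse
contracts no divisors. The stable base locus of a $\QQ$-Cartier
divisor $L$ is denoted by $\bB(L)$. A \emph{Calabi--Yau variety} is a
normal projective variety with canonical singularities and
$K\sim_\QQ 0$.

Let $\omega\neq 0$ be a rational form of top degree, $g\neq 0$ a
rational function, and $\delta\in\QQ$. The expression
$\Gamma=-\Div\omega+\delta\Div g$ defines a $\QQ$-divisor on every
normal birational model $X$. We have $K_X+\Gamma\sim_\QQ 0$ and
\begin{equation}\label{eq:discr}
a(E,X,\Gamma)=\ord_E\omega-\delta\ord_E g .
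\end{equation}

Suppose that $X$ is smooth and projective, $\Div\omega$ has simple
normal crossings, and the poles of $\omega$ are simple. Then
$\ord_E\omega\geq -1$ for all $E$. If equality holds, then $E$ is
obtained by finitely many blow ups of its successive centers, and
these centers are strata of the polar divisor of $\omega$
(see~\cite{KM98}, 2.31 and 2.45).

As in~\cite{Pr07}, \emph{the Newton polytopes of the polynomials we
classify are assumed to contain the origin in the interior}.

\section{Weak Landau--Ginzburg models and their compactifications}

\point Let $f$ be a Laurent polynomial with Newton polytope $P$. Let
$a_j(f)$ be the constant term of $f^j$, and let
$\Phi_f=\sum_{j\geq 0}a_j(f)t^j$. For a vector $\nu$ of the dual
lattice put
$$
h_f(\nu)=-\min_{u\in P}\langle\nu,u\rangle,\qquad\text{and let}\qquad
m(f)=\min_{\nu\neq 0}h_f(\nu).
$$
Primitive vectors $\nu$ correspond to \emph{toric divisors} over
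$\TT$, and $h_f(\nu)$ is the order of the pole of $f$ along such a
divisor. By the previous section, applied to $\PP^n$, the toric
divisors are exactly the divisors along which $\Omega$ has a pole.
Thus our assumption on $P$ says that $f$ has a pole wherever $\Omega$
has one. This assumption and the number $m(f)$ are therefore
preserved by equivalence. So is the series $\Phi_f$; for mutations
this is shown in~\cite{ACGK12}.

\point {\bf Proposition.}\label{prop:series} {\it If $f$ and $g$ are
equivalent, then $\Phi_f=\Phi_g$.}

\Proof Let $g=f\circ\varphi$ and $\varphi^*\Omega=c\,\Omega$. The map
$\varphi$ is a morphism to $\TT$ outside some hypersurface. Choose a
compact torus $\gamma=\{|x_i|=r_i\}$ on which one monomial of the
equation of this hypersurface dominates the sum of the others. Then
$\varphi_*[\gamma]=d[\gamma]$ in $H_n(\TT,\ZZ)$ for some integer $d$.
Integrating $\varphi^*(f^j\Omega)$ over $\gamma$ gives
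$c\,a_j(g)=d\,a_j(f)$. The case $j=0$ shows that $c=d$. \qed

\point {\bf Definition.} We call $f$ \emph{a Calabi--Yau polynomial}
if for general $\lambda\in\CC$ the hypersurface $\{f=\lambda\}$ is
birational to a Calabi--Yau variety.

Let $X$ be a smooth Fano variety of dimension $n$, and let
$$
I^X=1+\sum_{d\geq 2}d!\,\langle\tau_{d-2}[\mathrm{pt}]\rangle_d\,t^d
$$
be its regularized quantum period; here $d$ is the anticanonical
degree of a curve class. A Calabi--Yau polynomial $f$ in $n$
variables is \emph{a weak Landau--Ginzburg model} for $X$ if
$\Phi_f=I^X$.

A weak model is \emph{toric} if there is a flat projective family
over a smooth curve with the following properties. Its general fiber
is a smooth Fano variety deformation equivalent to $X$, its special
fiber is a normal toric variety $T$, and the Newton polytope of $f$
is the convex hull of the primitive generators of the rays of the fan
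of $T$.

\point {\bf Definition.} \emph{The level} of $f$ is the smallest
positive integer $k$ for which there is a normal projective variety
$Z$, birational to $\TT$, such that on $Z$
$$
D=-\Div\Omega\geq 0\qquad\text{and}\qquad \Div f+kD\geq 0 .
$$

\medskip

The level depends only on the equivalence class. Taking $Z=\PP^n$, we
see that polynomials with support in a fixed finite set have bounded
level. Our main theorem is the converse. First we estimate the level
of a Calabi--Yau polynomial.

\point {\bf Proposition.}\label{prop:minimal} {\it Let $f$ be a
Calabi--Yau polynomial and $m=m(f)$. There is a projective
$\QQ$-factorial terminal variety $Z$, birational to $\TT$, such that
$f\colon Z\to\PP^1$ is a morphism with connected fibers, the divisor
$D=-\Div\Omega$ is effective and reduced, and $f^*(\infty)=mD$. In
particular, the level of $f$ is at most $m$.}

\medskip

We call such a variety $Z$ \emph{a minimal compactification} of $f$.

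\Proof Take a smooth projective compactification of $\TT$ on which
$f$ is a morphism. Its general fiber has a good minimal model. Hence
the total space has a good minimal model $Z$ over $\PP^1$
(\cite{HX13}, Theorem 2.12). It is $\QQ$-factorial and terminal.
Since the general fiber is connected and has Kodaira dimension zero,
$K_Z$ is $\QQ$-linearly trivial over $\PP^1$.

All poles of $\Omega$ lie over $\infty$. So $\Div\Omega$ is effective
and numerically trivial on a general fiber, and hence it is vertical.
Being trivial over $\PP^1$, it has the form
$\sum c_\lambda f^*(\lambda)$ with $c_\lambda\in\QQ$, and
$c_\lambda\geq 0$ for $\lambda\neq\infty$. For a divisor $E$ over $Z$
that lies over $\lambda$ we have
\begin{equation}\label{eq:ord}
\ord_E\Omega=a(E,Z,0)+c_\lambda\ord_E f^*(\lambda),
\qquad a(E,Z,0)\geq 0 .
\end{equation}
For $\lambda\neq\infty$ the polynomial $f-\lambda$ is not a monomial,
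so we can take for $E$ a component of its zero divisor in $\TT$. This
gives $c_\lambda=0$. Taking a toric divisor gives $c_\infty<0$. Hence
$\Omega$ has a pole, necessarily simple, along each component of
$f^{-1}(\infty)$. So $f^*(\infty)=m'D$ with $m'=-1/c_\infty$.

By~\eqref{eq:ord}, the pole of $f$ along a toric divisor $E$ has
order $m'(1+a(E,Z,0))\geq m'$, with equality for the components of
$D$. Thus $m'=m$. \qed

\point {\bf Proposition.}\label{prop:index} {\it If $n\geq 3$, then
$m$ is the Cartier index of $K_Z$.}

\Proof We first show that $D$ is simply connected. Resolve the map
$\PP^n\dashrightarrow Z$ by blowing up smooth centers that have
normal crossings with the transforms of the coordinate hyperplanes
and the exceptional divisors. We get a morphism $W\to Z$. Let $D_W$
be the polar divisor of $\Omega$ on $W$.

If the center of a blow up is a stratum of the polar divisor, the
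dual complex of this divisor undergoes a stellar subdivision.
Otherwise the dual complex does not change. So the dual complex of
$D_W$ is a sphere of dimension $n-1\geq 2$. The components of $D_W$
are smooth and rational, hence simply connected. By van Kampen's
theorem, $D_W$ is simply connected. By the Koll\'ar--Shokurov
connectedness theorem (\cite{KM98}, 5.48), applied to $(Z,D)$, the
surjection $D_W\to D$ has connected fibers. Hence $D$ is simply
connected too.

Let $r$ be the Cartier index of $K_Z\sim -D$. It divides $m$; put
$d=m/r$. Let $U\subset Z$ be the preimage of a small disc around
$\infty$. It is homotopy equivalent to $D$. The function $1/f$ on $U$
has divisor $d\cdot rD$, and $rD$ is Cartier, so $1/f$ is locally a
$d$-th power. As $U$ is simply connected, $1/f$ has a holomorphic
$d$-th root on $U$. This root is constant on the fibers of $f$, so it
descends to the disc. Therefore $d=1$. \qed

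\point {\bf Corollary.}\label{cor:level} {\it Let $f$ be a
Calabi--Yau polynomial in $n$ variables.
\begin{enumerate}
\item If $f$ is a toric model for $X$ and $h^0(X,-kK_X)\geq 2$, then
$m(f)\leq k$.
\item If $n=3$, then $m(f)$ divides $\mathrm{lcm}(1,2,\ldots,24)$.
\item If $n\geq 3$ and $f$ has a Gorenstein minimal compactification,
then $m(f)=1$.
\end{enumerate}}

\Proof (1) The total space of the degeneration is normal near $T$.
Its reflexive sheaf $\mathcal O(-kK)$ is flat over the curve. The
restriction of this sheaf to $T$ is torsion free, so it embeds in
$\mathcal O_T(-kK_T)$. By Kodaira vanishing, $h^0(X,-kK_X)$ is a
deformation invariant, and semicontinuity gives
$h^0(T,-kK_T)\geq 2$. A basis of $H^0(T,-kK_T)$ is indexed by the
lattice vectors $\nu$ with $h_f(\nu)\leq k$. So one of them is
nonzero.

(2) We argue as Kawamata does for $\QQ$-Fano threefolds~\cite{Ka92}.
Let $r_i$ be the indices of the points in the basket of the terminal
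threefold $Z$. Their least common multiple is the Cartier index of
$K_Z$, that is, $m$. By~\cite{Re87}, Corollary 10.3,
$$
24\chi(\mathcal O_Z)=-K_Z\cdot c_2(Z)+\sum\Bigl(r_i-\frac1{r_i}\Bigr).
$$
Here $\chi(\mathcal O_Z)=1$, since $Z$ is rational. A general fiber
$Y$ of $f$ lies in the smooth locus of $Z$ and has trivial normal and
canonical bundles. Hence $-K_Z\cdot c_2(Z)=c_2(Y)/m\geq 0$. It
follows that $r_i\leq 24$ for all $i$.

(3) This is a case of Proposition~\ref{prop:index}. \qed

\section{Deformations of Laurent polynomials}

In this section $C$ is a smooth affine curve with a point $0$, and we
freely shrink it around this point. A subscript $0$ denotes the
restriction to the fiber over $0$. Equivalences of divisors on total
spaces are taken over $C$.

The next lemma describes the effect of a relative MMP on the special
fiber. Its argument comes from de Fernex and Hacon~\cite{dFH11} and
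from Hacon, McKernan, and Xu~\cite{HMX18}. We prove the version that
we need.

\point {\bf Lemma.}\label{lem:mmp} {\it Let $\cX$ be a normal
$\QQ$-factorial variety, projective over $C$, whose fiber $X_0$ is a
normal variety. Let $\Theta\geq 0$ be a $\QQ$-divisor whose support
does not contain $X_0$. Suppose that $\Theta$ and $K_\cX+\Theta$ are
big over $C$, that $(X_0,\Theta_0)$ is terminal, and that no
component of $\Theta_0$ lies in $\bB=\bB(K_{X_0}+\Theta_0)$. Then
there is a birational contraction $\cX\dashrightarrow\cX'$ to a
$\QQ$-factorial variety, projective over $C$, with the following
properties, where $\Theta'$ is the image of $\Theta$.
\begin{itemize}
\item[(a)] The divisor $K_{\cX'}+\Theta'$ is semiample. On the
generic fiber it has the same volume as $K_\cX+\Theta$.
\item[(b)] The pair $(\cX',X_0'+\Theta')$ is plt, and
$(X_0',\Theta_0')$ is terminal.
\item[(c)] The map $\cX'\dashrightarrow\cX$ is an isomorphism at the
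generic point of every prime divisor of $X_0'$.
\item[(d)] The prime divisors contracted by
$X_0\dashrightarrow X_0'$ are exactly those lying in $\bB$.
\end{itemize}}

\Proof By inversion of adjunction (\cite{KM98}, 5.50) we may assume
that $(\cX,X_0+\Theta)$ is plt. By~\cite{BCHM10}, a
$(K_\cX+\Theta)$-MMP over $C$ with scaling terminates, and its result
satisfies~(a).

Consider one step $\cX\dashrightarrow\cX'$, given by an extremal
contraction $g$. Since $X_0$ is numerically trivial, it is not
contracted, and the step is also a step for $K_\cX+X_0+\Theta$. So
$(\cX',X_0'+\Theta')$ is plt, and $X_0'$ is normal (\cite{KM98},
5.51). The set $\Exc(g)\cap X_0$ is covered by
$(K_{X_0}+\Theta_0)$-negative curves, so it lies in $\bB$.

On a common resolution, subtract the pullback of
$K_{\cX'}+X_0'+\Theta'$ from that of $K_\cX+X_0+\Theta$. By the
negativity lemma (\cite{KM98}, 3.39), the difference is effective and
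its support is the whole preimage of $\Exc(g)$. Restrict it to the
strict transform of $X_0$. For every divisor $E$ over $X_0$ we get
\begin{equation}\label{eq:monotone}
a(E,X_0,\Theta_0)\leq a(E,X_0',\Theta_0'),
\end{equation}
and the inequality is strict if the center of $E$ lies in $\Exc(g)$.

Suppose that the center of $E$ lies in $\Exc(g)$. Then $E$ is not a
component of $\Theta_0$, so the left side of~\eqref{eq:monotone} is
nonnegative. The right side is then positive, and $E$ is not a
divisor of $X_0'$. Outside $\Exc(g)$ the step is an isomorphism. This
proves (b) and (c) for one step, and it shows that only divisors
lying in $\bB$ are contracted.

By (c), $\Theta_0'$ is the image of $\Theta_0$. So a divisor of
$X_0'$ lying in $\bB(K_{X_0'}+\Theta_0')$ comes from a divisor lying
in $\bB$. Thus the hypotheses persist, and induction gives (b), (c),
and one half of (d).

Finally, let $E\subset X_0$ be a divisor that survives the whole MMP.
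By (a) and (c), some section of a multiple of $K_\cX+\Theta$ does not
vanish at the generic point of $E$. So $E\not\subset\bB$. \qed

\point {\bf Definition.} \emph{A triple} $(W,\omega,w)$ consists of
an $n$-dimensional variety, a nonzero rational $n$-form, and a
nonconstant rational function. It is \emph{Laurent} if it is
birational to $(\TT,c\,\Omega,f)$, where $c\in\CC^*$ and $f$ is a
Laurent polynomial with the origin in the interior of its Newton
polytope.

\emph{A log smooth family of triples} over a smooth variety $S$
consists of a smooth projective morphism $\cW\to S$ with connected
fibers, a rational section $\omega$ of the relative canonical bundle,
and a morphism $w\colon\cW\to\PP^1$ that is nonconstant on each
fiber. We require $\Supp(\Div\omega)\cup w^{-1}(\infty)$ to have
simple normal crossings relative to $S$.

\point {\bf Proposition.}\label{prop:open} {\it Let $(\cW,\omega,w)$
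be a log smooth family of triples over $C$. If its fiber over $0$ is
Laurent, then so are all but finitely many of its fibers.}

\Proof The Laurent structure gives a birational map
$W_0\dashrightarrow\PP^n\supset\TT$. We will extend this map to the
family. Let $H_0,\ldots,H_n$ be the coordinate hyperplanes. Orders of
zeros and poles can be read on $W_0$, so the poles of $\omega$ are
simple and lie in $w^{-1}(\infty)$.

\smallskip

\emph{Step 1: preparation.} Passing to an \'etale neighbourhood of
$0$, assume that all strata of the normal crossings divisor have
connected fibers. Blowing up strata of the polar divisor of $\omega$,
we arrange that it has components $\cH_0,\ldots,\cH_n$ whose fibers
over $0$ are the strict transforms of $H_0,\ldots,H_n$.

Choose a general $\lambda\in\CC$, so that $w^{-1}(\lambda)$ is smooth
over $C$ and fiberwise transversal to all strata. For a small
rational $\delta>0$ put
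$$
\Gamma=-\Div\omega+\delta\Div(w-\lambda).
$$
As $\delta$ is small, the same expression defines an effective
divisor on the model $\PP^n$ of $W_0$. On $\cW$ write
$\Gamma=\Delta-N$, where $\Delta$ and $N$ are effective and have no
common components. The coefficients of $\Delta$ are less than $1$,
and its components are poles of $\omega$ or components of
$w^{-1}(\lambda)$. The support of $N$ contains all zeros of $\omega$,
and all poles of $w$ that are not poles of $\omega$.

Blowing up intersections of components of $\Delta$, as in the proof
of~\cite{KM98}, 2.36, we make these components pairwise disjoint.
(After each blow up, $\Gamma$, $\Delta$, and $N$ are defined by the
same formulas.) Then $(W_0,\Delta_0)$ is terminal and
$K_\cW+\Delta\sim_\QQ N$.

Since $W_0$ is rational, $H^2(W_0,\mathcal O)=0$. So each line bundle
on $W_0$ extends to $\cW$ after a further \'etale base change. Choose
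a divisor $A$ on $\cW$, not containing $W_0$, whose restriction is
linearly equivalent to the strict transform of a general hyperplane
of $\PP^n$.

\smallskip

\emph{Step 2: contracting $N$.} Let $p\colon W'\to W_0$ and
$q\colon W'\to\PP^n$ be a common resolution. A component $E$ of
$p^*N_0$ is not a component of $\Delta_0$, so
$$
a(E,W_0,\Gamma_0)=a(E,W_0,\Delta_0)+\ord_E N_0>0 .
$$
Since $\Gamma_0$ is effective on $\PP^n$, formula~\eqref{eq:discr}
shows that $p^*N_0$ is $q$-exceptional.

Let $L$ be a general very ample divisor on $\cW$. The divisor
$Q=q^*q_*p^*L_0-p^*L_0$ is $q$-exceptional. If
$0\leq G\sim_\QQ N_0+\eta L_0$, then
$$
p^*G-q^*q_*p^*G=p^*N_0-\eta Q,
$$
because the two sides are $q$-exceptional and $\QQ$-linearly
equivalent. Hence $p^*G\geq p^*N_0-\eta Q$. So for small rational
$\eta>0$ we have
$$
\bB(N_0+\eta L_0)=\Supp N_0 .
$$

Apply Lemma~\ref{lem:mmp} to $\cW$ and $\Theta=\Delta+\eta L$, and
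call the result $\cX$. All components of $N_0$ are contracted. A
component of $N$ that survived on $\cX$ would meet $X_0$ in a
divisor, and by (c) this divisor would come from $N_0$. So $N$ is
contracted as well. Thus, for the image $\cB$ of $\Delta$,
$$
K_\cX+\cB\sim_\QQ 0\quad\text{and}\quad (X_0,\cB_0)\text{ is terminal}.
$$

The divisor $\cB$ is given on $\cX$ by the formula for $\Gamma$.
By~\eqref{eq:discr}, every prime divisor of $\PP^n$ has nonpositive
discrepancy with respect to $(X_0,\cB_0)$, so it is not exceptional
over $X_0$. Hence $X_0\dashrightarrow\PP^n$ is a birational
contraction.

Denote the image of $A$ on $\cX$ again by $A$. It is $\QQ$-Cartier.
By (c), $A_0$ is linearly equivalent to the strict transform of a
general hyperplane. Therefore $|A_0|$ has no fixed components, and
\begin{equation}\label{eq:sections}
H^0(X_0,jA_0)=H^0(\PP^n,\mathcal O(j))\qquad\text{for all } j\geq 0 .
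\end{equation}

\smallskip

\emph{Step 3: $A$ is big over $C$.} Fix an ample divisor $M$ on $\cX$
and put $A(t)=tA+(1-t)M$ for $t\in[0,1]$. Let $v(t)$ and $v_0(t)$ be
the volumes of $A(t)$ on the generic fiber and on $X_0$. Both
functions are continuous. By~\eqref{eq:sections}, $v_0$ is positive
on all of $[0,1]$.

Let $t$ be rational with $v(t)>0$. Then there is an effective
$G\sim_\QQ A(t)$, and we may assume that it does not contain $X_0$.
Put $\Theta=\cB+\varepsilon G$ for a small rational $\varepsilon>0$.
The pair $(X_0,\Theta_0)$ is terminal, and
$K_\cX+\Theta\sim_\QQ\varepsilon A(t)$. The stable base locus of
$A(t)$ on $X_0$ contains no divisors. So Lemma~\ref{lem:mmp} applies
and gives a model $\cX'$ such that $X_0\dashrightarrow X_0'$ is an
isomorphism in codimension one. The image of $A(t)$ on $\cX'$ is nef.
Its volume on a fiber is thus its top self-intersection, which does
not depend on the fiber. Hence $v(t)=v_0(t)$.

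By continuity, $v=v_0$ on the closure of the set $\{v>0\}$. So this
set is both open and closed in $[0,1]$. It contains $0$, and hence it
contains $1$.

\smallskip

\emph{Step 4: the torus.} Take $\Theta$ and $\cX'$ from Step 3 for
$t=1$. Let $\psi\colon\cX'\to\cV$ be the birational morphism onto a
normal variety defined by the image of $A$. The divisor
$K_{\cX'}+X_0'+\Theta'$ is $\QQ$-linearly trivial over $\cV$. So
$(\cV,V_0+\psi_*\Theta')$ is plt, and the fiber $V_0$ is a normal
variety, birational to $X_0'$. The image of $A_0$ on $X_0'$ is the
pullback of an ample $\QQ$-divisor on $V_0$. By~\eqref{eq:sections},
$V_0=\PP^n$, and $W_0\dashrightarrow V_0$ is the map we started with.
Thus $\cV\to C$ is smooth near $V_0$. Projective space is rigid, so
after shrinking $C$ all fibers are isomorphic to $\PP^n$.

The birational contraction $\cW\dashrightarrow\cV$ contracts $N$. So
on $\cV$ the divisor $\cD=-\Div\omega$ is effective, and its support
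contains all poles of $w$. We have $\cD_0=H_0+\ldots+H_n$. By
Zariski's Main Theorem and (c), the map $\cV\dashrightarrow\cW$ is an
isomorphism at the generic point of each $H_i$. So the $n+1$ divisors
$\cH_i$ survive on $\cV$ as components of $\cD$.

The degree of $\cD$ on a fiber is $n+1$. Hence there are no other
components, and each $\cH_i$ is a family of hyperplanes. These
hyperplanes are in general position over $0$, and so over all $s$ in
a Zariski neighbourhood of $0$. For such $s$ the complement of $\cD$
in $V_s$ is a torus, $\omega_s$ is proportional to $\Omega$, and
$w_s$ is regular on this torus. Finally, the center on $W_s$ of any
toric divisor lies in the polar divisor of $\omega_s$, hence in
$w_s^{-1}(\infty)$. So the origin is an interior point of the Newton
polytope of $w_s$. \qed

\section{Main theorem}

\point {\bf Theorem.}\label{thm:main} {\it For all $n$ and $k$ there
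are a finite set $\Pi\subset\ZZ^n$ and a number $b$ with the
following properties.
\begin{enumerate}
\item Every Laurent polynomial in $n$ variables of level at most $k$
is equivalent to a polynomial with support in $\Pi$.
\item For each power series $I$, the polynomials $f$ in $n$ variables
of level at most $k$ with $\Phi_f=I$ form at most $b$ equivalence
classes.
\end{enumerate}}

\medskip

We use the following two results.

\point {\bf Theorem} [Birkar,~\cite{Bi23}, Theorem 1.6].%
\label{thm:birkar} {\it Fix $n$ and $\varepsilon>0$. Consider the
rationally connected projective varieties $Z$ of dimension $n$ that
admit an $\varepsilon$-lc pair $(Z,B)$ with $-(K_Z+B)$ nef. They form
a bounded family up to isomorphism in codimension one.}

\point {\bf Theorem} [Duistermaat--van der Kallen,~\cite{DvdK98}].%
\label{thm:dvdk} {\it Let $g$ be any element of
$\CC[x_1^{\pm1},\ldots,x_n^{\pm1}]$. If $a_j(g)=0$ for all $j\geq 1$,
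then the convex hull of the support of $g$ does not contain the
origin.}

\point {\bf Proof of Theorem~\ref{thm:main}.} Let $f$ have level at
most $k$, and let $Z$ and $D$ be as in the definition of the level.

\smallskip

\emph{Step 1: a Calabi--Yau pair with bounded singularities.} For a
general $\lambda\in\CC$ put
$$
B=D+\frac1{2k}\Div(f-\lambda).
$$
Then $B\geq 0$ and $K_Z+B\sim_\QQ 0$. By~\eqref{eq:discr},
$$
1+a(E,Z,B)=1+\ord_E\Omega-\frac1{2k}\ord_E(f-\lambda).
$$
If $E$ is toric, then $f$ has a pole along $E$, and this number is at
least $\frac1{2k}$. If $E$ is not toric and
$\ord_E(f-\lambda)\leq 0$, then it is at least $1$.

In the remaining case $E$ lies over $\lambda$. Take a smooth
projective model, independent of $\lambda$, on which $f$ is a
morphism. Its fiber over $\lambda$ is smooth, and $\Omega$ is regular
near this fiber. So $\Omega/(f-\lambda)$ has at most a simple pole
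along $E$, that is, $\ord_E(f-\lambda)\leq 1+\ord_E\Omega$. Our
number is then at least $\frac12$. Thus $(Z,B)$ is $\frac1{2k}$-lc.

\smallskip

\emph{Step 2: the triples $(\TT,\Omega,f)$ are birationally bounded.}
The conditions on $Z$ in the definition of the level are not affected
by isomorphisms in codimension one. So by Theorem~\ref{thm:birkar} we
may assume that $Z$ is embedded in a projective space with degree at
most $d=d(n,k)$.

Take general linear forms $l_0,\ldots,l_{n+1}$, and put $y_i=l_i/l_0$
and $H=\{l_0=0\}\subset Z$. The functions $y_1,\ldots,y_{n+1}$
generate the function field of $Z$. The map $(l_0:\ldots:l_n)$ is a
finite morphism to $\PP^n$; let $R\geq 0$ be its ramification
divisor. Consider the rational functions
$$
g=\frac{dy_1\wedge\ldots\wedge dy_n}{\Omega},\qquad u=g^kf .
$$
We have $\Div g=R+D-(n+1)H$. Hence the polar divisors of
$y_1,\ldots,y_{n+1},g,u$ are all at most $k(n+1)H$. These functions
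map $Z$ birationally onto a subvariety of $\PP^{n+3}$ of degree at
most $(k(n+1))^nd$. This subvariety determines the triple, since
\begin{equation}\label{eq:triple}
\Omega=g^{-1}dy_1\wedge\ldots\wedge dy_n,\qquad f=ug^{-k}.
\end{equation}

Subvarieties of $\PP^{n+3}$ of bounded degree are fibers of one
family over a scheme of finite type. Let $\Sigma$ be the set of
points of this scheme whose fibers arise from our polynomials.

\smallskip

\emph{Step 3: proof of \textup{(1)}.} Let $S$ be a closed subvariety
of the base in which $\Sigma\cap S$ is dense. By Noetherian
induction, it is enough to find a finite subset of $\ZZ^n$ that
serves all points of $\Sigma$ in some dense open subset of $S$. This
is clear if $S$ is a point, so let $\dim S>0$.

By density, the generic fiber over $S$ is geometrically integral,
and~\eqref{eq:triple} makes it a triple. Resolve this triple and
shrink $S$. We get a log smooth family of triples over $S$, fiberwise
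birational to the original one. At least one fiber is Laurent, say
the fiber over $s_0\in\Sigma$.

The family is defined over a countable algebraically closed field
$F\subset\CC$. Call a point of $S$ \emph{$F$-generic} if it lies on
no proper subvariety defined over $F$. Take an irreducible curve in
$S$ through $s_0$ and an $F$-generic point. All but countably many of
its points are $F$-generic. Proposition~\ref{prop:open}, applied to
the normalization of this curve, shows that some $F$-generic fiber is
Laurent.

The birational map from this fiber to the torus, the constant $c$,
and the Laurent polynomial are defined over a finitely generated
extension of $F(S)$. Spread them out. We obtain a dominant morphism
$S'\to S$ and a Laurent polynomial $f'$ with coefficients in
$\mathcal O(S')$, such that for general $s'\in S'$ the triple over
the image of $s'$ is birational to $(\TT,c(s')\Omega,f'_{s'})$. These
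images fill a dense open subset of $S$. So the support of $f'$ is the
required finite set.

\smallskip

\emph{Step 4: proof of \textup{(2)}.} Let $V=\CC^\Pi$ be the vector
space spanned by the monomials from $\Pi$. The torus $\TT$ acts on
$V$ by rescaling the variables, and the functions $a_j$ are
homogeneous invariants. By Theorem~\ref{thm:dvdk}, a common zero of
$a_1,a_2,\ldots$ has its support in an open half-space. So all
homogeneous invariants of positive degree vanish at it.

By the Nullstellensatz, the ideal $(a_1,a_2,\ldots)$ has finite
codimension in the finitely generated graded ring $\CC[V]^\TT$. Hence
$\CC[V]^\TT$ is a finite module over $\CC[a_1,a_2,\ldots]$. Let $b$
be the number of its generators. Then at most $b$ points of
$\Spec\CC[V]^\TT$ have prescribed values of all $a_j$.

Each of these points corresponds to exactly one closed orbit. The
orbit of a polynomial with the origin in the interior of its Newton
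polytope is closed, and it consists of equivalent polynomials. It
remains to apply (1) and Proposition~\ref{prop:series}. \qed

\point {\bf Theorem.}\label{thm:fano} {\it
\begin{enumerate}
\item A smooth Fano variety has finitely many toric Landau--Ginzburg
models up to equivalence. Moreover, the toric models of all smooth
Fano varieties of a given dimension form finitely many classes.
\item There is a finite subset of $\ZZ^3$ that supports, up to
equivalence, every Calabi--Yau polynomial in three variables. The
weak models of all smooth Fano threefolds form finitely many classes.
\item For each $n\geq 3$, both assertions of \textup{(2)} hold in
dimension $n$ for the polynomials that have a Gorenstein
\textup{(}for instance, smooth\textup{)} minimal compactification.
\end{enumerate}}

\Proof Smooth Fano varieties of dimension $n$ form finitely many
deformation families~\cite{KMM92}. The series $I^X$ and the numbers
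$h^0(X,-kK_X)$ are constant in each family. By
Proposition~\ref{prop:minimal} and Corollary~\ref{cor:level}, the
level is bounded in each of the three cases. Apply
Theorem~\ref{thm:main}. \qed

\point {\bf Remark.} The equality $\Phi_f=I^X$ alone does not give
finiteness. The polynomials $f(x_1^j,\ldots,x_n^j)$, $j\geq 1$, all
have the series $\Phi_f$. They are pairwise non-equivalent, since
their invariants $m$ are equal to $j\cdot m(f)$.

\point {\bf Remark.} Proposition~\ref{prop:index} and the first
assertion of Theorem~\ref{thm:fano}(2) have no analogues in two
variables. Blow up nine smooth points of a nodal plane cubic, chosen
so that the normal bundle of its strict transform $D$ has order $m$.
The result is a Halphen surface $Z$, with an elliptic fibration that
has the multiple fiber $mD$. By~\cite{GHK15}, Proposition 1.3, the
surface $Z\setminus D$ contains a torus whose form $\Omega$ has
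divisor $-D$ on $Z$. The fibration restricts to a Calabi--Yau
polynomial $f$ with $m(f)=m$, and $m$ is arbitrary.

\section{Listing weak Landau--Ginzburg models}

\point {\bf Corollary.}\label{cor:list} {\it Consider the Laurent
polynomials in $n$ variables of level at most $k$.
\begin{enumerate}
\item There is $r=r(n,k)$ such that the numbers
$a_1(f),\ldots,a_r(f)$ determine the series $\Phi_f$.
\item The toric Fano varieties whose fan polytopes are Newton
polytopes of these polynomials have only finitely many anticanonical
Hilbert functions. In particular, they have finitely many degrees.
\end{enumerate}}

\Proof (1) In the notation of Step 4 above, $\CC[V]^\TT$ is finitely
generated and is finite over $\CC[a_1,a_2,\ldots]$. By the
Artin--Tate lemma, the latter ring is generated by finitely many of
the $a_j$.

(2) Let $T$ be such a toric variety, and let $h(E)$ be the order of
the pole of $f$ along a toric divisor $E$. Then
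$$
h^0(T,-jK_T)=\#\{\nu: h_f(\nu)\leq j\}=1+\sum_E\lfloor j/h(E)\rfloor .
$$
The right side depends only on the equivalence class of $f$. It is
also determined by the Newton polytope of any member of this class,
and there are finitely many polytopes with vertices in $\Pi$. \qed

\point {\bf Strategy.} In~\cite{Pr07} one looks for a model of $X$ by
choosing a polytope from a finite list and solving finitely many of
the equations that express $\Phi_f=I^X$. There the finiteness of the
list rests on conjectures about canonical toric degenerations.

Theorem~\ref{thm:main} and Corollary~\ref{cor:list} show that a
search of this kind is exhaustive, provided that the list is large
enough. In each dimension there are a finite set $\Pi$ and a number
$r$ that work for all smooth Fano varieties. Among the polynomials
with support in $\Pi$ and with the origin in the interior of the
Newton polytope, the first $r$ equations have finitely many solutions
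up to rescaling of the variables. Every toric model of $X$, and in
dimension three every weak one, is equivalent to one of these
solutions.

Two problems remain.

\point {\bf Problem.}\label{prob:index} {\it Bound $m(f)$ for all
Calabi--Yau polynomials in $n\geq 4$ variables.}

\medskip

By Proposition~\ref{prop:index}, this amounts to bounding the Cartier
index of $K_Z$. Theorem~\ref{thm:birkar} does not give such a bound
directly, because the index may change under an isomorphism in
codimension one. A solution would extend Theorem~\ref{thm:fano}(2) to
all dimensions $n\geq 3$.

\point {\bf Problem.} {\it Find $\Pi$ explicitly for $n=3$. Determine
how the equivalence classes of weak models split into mutation
classes.}

\end{document}
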